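\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Pu}{\mathcal{P}}
\newcommand{\EP}{\mathcal{E}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\Eb}{\overline{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Compositions of D-finite power series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all pairs of D-finite power series $f$ and $g$ whose composition $f(g)$ is D-finite. We first show that, for transcendental $f$ and $g$, the series $f(g)$ is transcendental over the field generated by all D-finite series, unless $g$ is an algebraic function of an abelian integral or of its exponential. We then list the pairs with D-finite composition. As a consequence, a sequence of moments and its free cumulants are both P-recursive only when their generating series are algebraic.
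\end{abstract}
\maketitle

\section{Introduction}

This work is motivated by a basic question on \emph{D-finite} power series, that is, formal solutions of linear differential equations with polynomial coefficients. These series form a ring. R.P.\,Stanley \cite{Stanley} showed that $f(g)$ is D-finite if $f$ is D-finite and $g$ is \emph{algebraic}, and he observed that this fails if $g$ is only assumed to be D-finite. It does not always fail: $\cos(\lambda\arcsin x)$ is hypergeometric. Here we find all D-finite $f$ and $g$ for which $f(g)$ is D-finite.

The answer was known for some particular outer functions. W.A.\,Harris and Y.\,Sibuya \cite{HS1} proved that $g$ and $1/g$ are both D-finite if and only if $g'/g$ is algebraic. Other algebraic functions of $g$ were studied by the same authors \cite{HS2} and by S.\,Sperber \cite{Sperber}. M.F.\,Singer \cite{Singer} brought differential Galois theory into the subject and settled, among others, the cases in which $f$ is an algebraic function of positive genus or the exponential. For single-valued functions there is a theorem of N.\,Steinmetz \cite{Steinmetz}: if $f$ is meromorphic in the plane, $g$ is entire and both are transcendental, then $f(g)$ is not D-finite. Its proof rests on Nevanlinna theory and does not apply to multivalued functions or to divergent series. A.\,Jim\'enez-Pastor, V.\,Pillwein and Singer \cite{JPS} placed compositions in the hierarchy of D$^n$-finite series, and used iterated exponentials to show that this hierarchy is strict. To our knowledge, the case of a general outer function has remained open.

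It turns out that, apart from algebraic and polynomial substitutions, every example comes from one of the groups $\Ga$ and $\Gm$. Namely, there is a series $u$ with algebraic derivative such that $g$ is a polynomial in $u$ or a Laurent polynomial in $e^u$, and $f(g)$ is an exponential polynomial in $u$. To prove this we correct each infinitesimal Galois symmetry by a multiple of $d/dx$, so that it fixes $g$. The corrected derivations act on solutions of the equation of $f$. Comparing the two actions along a one-dimensional subgroup reduces the problem to equations of order one, to which a lemma of J.\,Ax \cite{Ax} and M.\,Rosenlicht \cite{Rosenlicht} applies. The argument is related to the use of connection forms in the Ax--Schanuel theorem of D.\,Bl\'azquez-Sanz, G.\,Casale, J.\,Freitag and J.\,Nagloo \cite{BCFN}, although we do not use that theorem. We make no assumption on the Galois groups, on the singularities or on convergence.

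We work over an arbitrary algebraically closed differential field with constants $\C$. In \S\,\ref{Sder} we introduce the corrected derivations and carry out the reduction to order one (Proposition\,\ref{commutative}). In \S\,\ref{Sdep} we determine when $f(g)$ is algebraic over solutions of linear equations (Theorem\,\ref{field theorem}). Section\,\ref{Sclass} contains the classification, first for differential fields (Theorem\,\ref{ring theorem}) and then for power series (Theorem\,\ref{main}), which is our main result.

The last section applies these results to generating series. We compute the exact level of iterated compositions in the hierarchy of \cite{JPS} (Corollary\,\ref{levels}), and we show that the examples coming from $\Ga$ and $\Gm$ disappear when $g$ has integer coefficients (Corollary\,\ref{integer}). We also treat the equations $M(x)=B(xM(x)^r)$, which include the relation between moments and free cumulants (Corollary\,\ref{scheme}), and cogrowth series of free products (Corollary\,\ref{cogrowth}).

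\section{Preliminaries}

Let $\Pu$ be the field of formal Puiseux series in $x$ over $\C$. It is algebraically closed. We fix an algebraically closed differential extension $(\U,\partial)$ of $(\Pu,d/dx)$, with constants $\C$, in which every linear differential equation over $\U$ has a fundamental system of solutions. Such a field is obtained by iterating Picard--Vessiot extensions and algebraic closures. We write $a'=\partial a$, and we denote by $K^{alg}$ the algebraic closure in $\U$ of a subfield $K$.

A \emph{base field} is an algebraically closed differential subfield $k$ of $\U$ which contains $\C$. We let $D(k)$ be the ring of those elements of $\U$ which satisfy a non-trivial homogeneous linear differential equation over $k$, and we put
\[
F(k):=k(D(k))^{alg}.
\]
This is again a base field. The main example is $k_0:=\C(x)^{alg}$. A series in $\Pu$ is D-finite if and only if it belongs to $D(k_0)$.

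\begin{fact}[{\cite[Ch.\,1]{vdPS}}]\label{PV}
Let $k$ be a base field. Every finite subset of $D(k)$ lies in a Picard--Vessiot ring $R\subseteq D(k)$ over $k$. Let $E$ be the fraction field of such a ring, $\Eb:=E^{alg}$, $G$ the Galois group and $\lie$ its Lie algebra. Then:

\emph{(1)} $G$ is connected, $E^G=k$, and $R$ is $G$-equivariantly isomorphic to the $k$-algebra $k\otimes_\C\C[G]$. In particular, $R$ is integrally closed and each of its elements lies in a finite-dimensional $G$-stable $\C$-subspace.

\emph{(2)} $\lie$ acts on $\Eb$ by $k$-derivations which commute with $\partial$. Every $k$-derivation of $\Eb$ is an $\Eb$-linear combination of these.
\end{fact}

\begin{fact}\label{Galois}
\emph{(1)} \cite[\S\S\,1.3, 1.4]{Katz} The identity component of the Galois group of a linear differential system is unchanged by algebraic extensions of the field of coefficients, and its formation commutes with extensions of the algebraically closed field of constants.

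\emph{(2)} \cite[Prop.\,1.31]{vdPS} If the matrix of a system lies in the Lie algebra of an algebraic group $H$ defined over the constants, then its Galois group is conjugate to a subgroup of $H$.
\end{fact}

The first two items of the next statement are standard, and the third one is Rosenlicht's theorem on units \cite{RosenlichtUnits}.

\begin{fact}\label{groups}
Let $G$ be a connected linear algebraic group over $\C$, with Lie algebra $\lie$.

\emph{(1)} $\lie$ is spanned by the Lie algebras of the subgroups of $G$ isomorphic to $\Ga$ or $\Gm$.

\emph{(2)} Every linear form on $\lie$ which vanishes on $[\lie,\lie]$ is a linear combination of differentials of algebraic homomorphisms from $G$ to $\Ga$ or $\Gm$.

\emph{(3)} For any algebraically closed $k\supseteq\C$, every unit of $k\otimes_\C\C[G]$ is the product of an element of $k^*$ and a character of $G$.
\end{fact}

\begin{fact}[{\cite{Ax}, \cite[Prop.\,4]{Rosenlicht}}]\label{AxR}
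Let $k\subseteq K$ be fields of characteristic zero, with $k$ algebraically closed, and let $e_1,\ldots,e_m\in k$ be linearly independent over $\Q$. If $w_0\in K$ and $w_1,\ldots,w_m\in K^*$ satisfy $dw_0+\sum_{i=1}^m e_i\,dw_i/w_i=0$ in the module of differentials $\Omega_{K/k}$, then $w_0,\ldots,w_m\in k$.
\end{fact}

We now express composition in the language of differential fields. Given a base field $k$ and $g\in\U\setminus k$, we write throughout the paper
\[
Y:=\C(g)^{alg}\qquad\text{and}\qquad \delta:=\frac{1}{g'}\,\partial .
\]
Thus $\delta$ restricts to $d/dg$ on $Y$, and $Y\cap k=\C$. All of the above applies to $(\U,\delta)$, for which $Y$ is a base field. We let $D_g$ be the ring of elements of $\U$ annihilated by a non-zero operator in $Y[\delta]$.

If $f\in\C[[y]]$ and $g\in x\C[[x]]$ then $\delta^j(f(g))=f^{(j)}(g)$. Hence $f$ is D-finite if and only if $f(g)\in D_g$, and $f$ is algebraic if and only if $f(g)\in Y$. Our problem is therefore to compute $D_g\cap D(k)$.

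\begin{definition}\label{exceptional}
We say that $g\in\U\setminus k$ is \emph{additive} over $k$ if $z'\in k$ for some $z\in Y\setminus\C$, and \emph{multiplicative} over $k$ if $z'/z\in k$ for some $z\in Y\setminus\C$. In both cases we call $g$ \emph{exceptional}. A \emph{parameter} of an exceptional $g$ is any $u\in\U$ such that $u'$ is a non-zero element of $Yg'\cap k$.
\end{definition}

Parameters exist, because $z'$ and $z'/z$ belong to $Yg'$. For a parameter $u$ we put $\partial_u:=(u')^{-1}\partial$. We let $\EP(u)$ be the $\C$-algebra of elements of $\U$ annihilated by a non-zero polynomial in $\partial_u$ with constant coefficients. If $u\in\Pu$ has positive order, these are the series $H(u)$, where $H$ is an \emph{exponential polynomial}, \emph{i.e.}, a finite sum $H(t)=\sum c_{j,\lambda}t^je^{\lambda t}$ with $j\geq0$ and $c_{j,\lambda},\lambda\in\C$.

\begin{lemma}\label{parameter}
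Let $g$ be exceptional over $k$, with parameter $u$.

\emph{(1)} $Yg'\cap k=\C u'$, and $g$ is not both additive and multiplicative.

\emph{(2)} $\EP(u)\subseteq D_g\cap D(k)$.

\emph{(3)} If $g$ is additive then $u\in Y$ and $\EP(u)\cap Y=\C[u]$. If $g$ is multiplicative and $z$ is as in Definition\,\emph{\ref{exceptional}}, then each element of $\EP(u)\cap Y$ is a Laurent polynomial in some root $z^{1/n}$.
\end{lemma}
\begin{proof}
(1) The quotient of two non-zero elements of $Yg'\cap k$ lies in $Y\cap k=\C$. If $g$ were of both kinds, we would get $dz_0=c\,dz_1/z_1$ for non-constant rational functions $z_0,z_1$ on a complex curve and some $c\in\C^*$. This is impossible, as the right-hand side has a non-zero residue.

(2) It suffices to note that $\partial_u$ belongs to both $k^*\partial$ and $Y^*\delta$.

(3) By (1), the parameter is unique up to an affine change, which does not affect $\EP(u)$. In the additive case we may thus take $u=z$. Then $Y=\C(u)^{alg}$, and an exponential polynomial which is an algebraic function is a polynomial. In the multiplicative case we may take $u'=z'/z$. Then $Y=\C(z)^{alg}$ embeds in the field of Puiseux series in $z$, where $\partial_u=z\,d/dz$. A series annihilated by a non-zero polynomial in $z\,d/dz$ has only finitely many terms.
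\end{proof}

\section{Derivations which fix the inner function}\label{Sder}

In this section we fix $k,R,E,\Eb,G$ and $\lie$ as in Fact\,\ref{PV}, and an element $g\in\Eb\setminus k$. Note that $Y\subseteq\Eb$ and that $\Eb$ is stable under $\delta$. For each $\xi\in\lie$ we consider the derivation of $\Eb$ given by
\[
\eta_\xi:=\xi-\xi(g)\,\delta .
\]

\begin{lemma}\label{eta}
\emph{(1)} Each $\eta_\xi$ vanishes on $Y$ and commutes with $\delta$. Moreover, $[\eta_\xi,\eta_\zeta]=\eta_{[\xi,\zeta]}$ for all $\xi,\zeta\in\lie$.

\emph{(2)} If $a\in\Eb$ and $\eta_\xi a=0$ for all $\xi\in\lie$, then $a\in Y$.
\end{lemma}
\begin{proof}
(1) We have $\eta_\xi g=0$, so $\eta_\xi$ vanishes on $Y$. The line $\Eb\partial$ is closed under brackets. It is also stable under brackets with $\lie$, since $\lie$ commutes with $\partial$. Hence $[\eta_\xi,\delta]$ and $[\eta_\xi,\eta_\zeta]-\eta_{[\xi,\zeta]}$ belong to $\Eb\partial$. Both annihilate $g$, and $g'\neq0$, so both are zero.

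(2) The identity
\begin{equation}\label{chain}
\theta(a)=\theta(g)\,\delta(a)
\end{equation}
holds for $\theta\in\lie$ by hypothesis, and therefore for every $k$-derivation $\theta$ of $\Eb$. In particular, every $k(g)$-derivation annihilates $a$, so $a\in k(g)^{alg}$.

Since $g$ is transcendental over $k$, there is a derivation $\partial_0$ of $\Eb$ which agrees with $\partial$ on $k$ and annihilates $g$. Now, \eqref{chain} holds trivially for $\partial$, and it holds for the $k$-derivation $\partial_0-\partial$. Thus $\partial_0a=0$. On $k(g)$ the derivation $\partial_0$ acts by differentiating coefficients, so its field of constants there is $\C(g)$. Its constants in $k(g)^{alg}$ are then algebraic over $\C(g)$, as required.
\end{proof}

\begin{lemma}\label{V}
Every non-zero $h\in D_g\cap\Eb$ lies in a finite-dimensional $\C$-subspace $V$ of $\Eb$ which is stable under all the $\eta_\xi$. Let $v_1,\ldots,v_n$ be a basis of $V$, and let $N:=(\delta^{i-1}v_j)_{i,j}$. Then $N$ is invertible, and the entries of $B:=(\delta N)N^{-1}$ belong to $Y$.
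\end{lemma}
\begin{proof}
Take a non-zero $L\in Y[\delta]$ with $Lh=0$, and let $V$ be the kernel of $L$ in $\Eb$. By Lemma\,\ref{eta}(1), each $\eta_\xi$ commutes with $L$, so it preserves $V$. The Wronskian matrix $N$ is invertible because the constants of $\delta$ are $\C$. If $A_\xi$ is the constant matrix of $\eta_\xi$ on $V$, then
\begin{equation}\label{NA}
\eta_\xi N=NA_\xi\qquad\text{and}\qquad\eta_\xi(\delta N)=(\delta N)A_\xi .
\end{equation}
Hence $\eta_\xi B=0$ for all $\xi$, and Lemma\,\ref{eta}(2) applies.
\end{proof}

The next result is the key step. Since the outer function has just one variable, a single one-dimensional subgroup of $G$ controls the whole Galois group of the system $\delta Z=BZ$.

\begin{proposition}\label{commutative}
Every $h\in D_g\cap\Eb$ belongs to a ring of the form
\[
Y[s_1,\ldots,s_p,t_1^{\pm1},\ldots,t_q^{\pm1}],\qquad p,q\geq0,
\]
where $s_i,t_j\in\Eb\setminus Y$, $\delta s_i\in Y$ and $\delta t_j/t_j\in Y$.
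\end{proposition}
\begin{proof}
We may assume that $h\neq0$. Take $N$ and $B$ as in Lemma\,\ref{V}. The ring $S:=Y[N,(\det N)^{-1}]\subseteq\Eb$ contains $h$, and it is a Picard--Vessiot ring over $(Y,\delta)$ for the system $\delta Z=BZ$. Let $G_S$ be its Galois group, which is connected.

\medskip
\noindent\emph{Claim. $G_S$ is commutative.}

\smallskip
\noindent\emph{Proof of the claim.}
Since $g\notin k$, by Facts\,\ref{PV}(2) and \ref{groups}(1) there are a one-dimensional algebraic subgroup $T$ of $G$ and an element $\xi$ of its Lie algebra such that $\xi(g)\neq0$. Let $\kappa$ be the kernel of $\xi$ in $\Eb$. This is an algebraically closed field which contains $E^T$ and does not contain $g$. As $E$ has transcendence degree one over $E^T$, we get
\[
\Eb=\kappa(g)^{alg}.
\]
The derivation $\Delta:=\xi(g)^{-1}\xi$ is $d/dg$ on this field, and it agrees with $\delta$ on $Y$. By Fact\,\ref{Galois}(1), the Galois group of $\Delta Z=BZ$ over $(\Eb,\Delta)$ is the extension of $G_S$ to $\kappa$.

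On the other hand, $\Delta=\delta+\xi(g)^{-1}\eta_\xi$, so \eqref{NA} gives
\[
\Delta N=BN+\xi(g)^{-1}NA_\xi .
\]
The change of unknown $Z=NM$, which is defined over $\Eb$, therefore transforms $\Delta Z=BZ$ into
\[
\Delta M=-\xi(g)^{-1}A_\xi M .
\]
The matrix of this system lies in the Lie algebra of the group of units of the commutative algebra $\kappa[A_\xi]$. The claim follows from Fact\,\ref{Galois}(2).\hfill$\Box$

\medskip
Thus $G_S\cong\Ga^p\times\Gm^q$. By Fact\,\ref{PV}(1), applied over $(Y,\delta)$, we have $S=Y[s_1,\ldots,s_p,t_1^{\pm1},\ldots,t_q^{\pm1}]$ with generators which are algebraically independent over $Y$. The group $G_S$ adds constants to the $s_i$ and multiplies the $t_j$ by constants. Hence $\delta s_i$ and $\delta t_j/t_j$ are invariant, so they belong to $Y$.
\end{proof}

When $g$ is exceptional, the derivations $\eta_\xi$ take a simple form.

\begin{lemma}\label{translation}
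If $g$ is exceptional with parameter $u$, then there is $\xi\in\lie$ such that $\xi-\eta_\xi=\partial_u$ on $\Eb$. The derivations $\xi$, $\eta_\xi$ and $\partial_u$ commute with each other.
\end{lemma}
\begin{proof}
After scaling $u$, we have $u'=z'$ or $u'=z'/z$ for some $z\in Y\setminus\C$. Accordingly, let $b:=\delta z$ or $b:=\delta z/z$, so that $u'=bg'$. For $\xi\in\lie$, the element $c(\xi):=b\,\xi(g)$ equals $\xi z$ or $\xi z/z$. Its derivative is $\xi(u')=0$, so $c(\xi)\in\C$. Since $g\notin k$, we can choose $\xi$ with $c(\xi)=1$, and then $\xi(g)\delta=(bg')^{-1}\partial=\partial_u$. Finally, $\xi$ commutes with $\partial_u$ because $u'\in k$.
\end{proof}

\section{Algebraic dependence on solutions of linear equations}\label{Sdep}

We keep the notation of \S\,\ref{Sder} and analyse the generators which appear in Proposition\,\ref{commutative}.

\begin{proposition}\label{order one}
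Let $t\in\Eb\setminus Y$ be such that either \emph{(i)} $\delta t\in Y$, or \emph{(ii)} $\delta t/t\in Y$. Then $g$ is exceptional over $k$, and $t$ belongs to the $Y$-span of $\EP(u)$, where $u$ is a parameter of $g$.
\end{proposition}
\begin{proof}
We work in $\Omega:=\Omega_{\Eb/k}$. Define $\tau\in\Omega$, $b\in Y$ and $\chi:\lie\to\Eb$ by
\[
\begin{array}{llll}
\tau:=dt, & b:=\delta t, & \chi(\xi):=\eta_\xi t & \text{ in case (i)},\\[2pt]
\tau:=dt/t,\quad & b:=\delta t/t,\quad & \chi(\xi):=\eta_\xi t/t & \text{ in case (ii)}.
\end{array}
\]
By Lemma\,\ref{eta}(1) we have $\delta(\chi(\xi))=\eta_\xi b=0$, so $\chi$ takes values in $\C$. The same lemma then shows that $\chi$ vanishes on $[\lie,\lie]$. By Facts\,\ref{groups}(2) and \ref{PV}(1), there are $a_0\in\Eb$, $a_1,\ldots,a_m\in\Eb^{\,*}$ and $e_1,\ldots,e_m\in\C$ such that, for all $\xi\in\lie$,
\[
\xi a_0\in\C,\qquad\frac{\xi a_i}{a_i}\in\C\quad(i\geq1),\qquad
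\chi(\xi)=\xi a_0+\sum_{i=1}^me_i\frac{\xi a_i}{a_i}.
\]
Passing to a basis of the $\Q$-span of $1,e_1,\ldots,e_m$, and replacing $a_1,\ldots,a_m$ by products of their rational powers, we may assume that $e_1=1$ and that the $e_i$ are linearly independent over $\Q$. The elements $a_0'$ and $a_i'/a_i$ $(i\geq1)$ are annihilated by $\lie$, so they belong to $k$.

The form $\tau-b\,dg$ takes the value $\chi(\xi)$ at $\xi$. Since $\lie$ spans the $k$-derivations of $\Eb$, we obtain
\begin{equation}\label{forms}
\tau=b\,dg+da_0+\sum_{i=1}^me_i\frac{da_i}{a_i}\qquad\text{in }\Omega .
\end{equation}

\medskip
\noindent\emph{Claim. There are $z_0\in Y$ and $z_1,\ldots,z_m\in Y^*$ with $b=\delta z_0+\sum_{i=1}^me_i\,\delta z_i/z_i$.}

\smallskip
\noindent\emph{Proof of the claim.}
Write $\Eb=\kappa(g)^{alg}$ and $\Delta=d/dg$ as in the proof of Proposition\,\ref{commutative}. Evaluating \eqref{forms} at the $k$-derivation $\Delta$, and using $e_1=1$ in case (ii), we get
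\[
b=\Delta w_0+\sum_{i=1}^me_i\frac{\Delta w_i}{w_i}
\]
for some $w_0,\ldots,w_m\in\kappa(g)^{alg}$. It remains to specialise the constants. Take a subfield $\kappa_0\subseteq\kappa$, finitely generated over $\C$, such that all the $w_i$ are algebraic over $\kappa_0(g)$. Then $\kappa_0(g,b,w_0,\ldots,w_m)$ is the function field of a family of curves over a complex variety with function field $\kappa_0$. This family maps to the fixed curve with function field $\C(g,b)$, and $\Delta$ is differentiation with respect to $g$ along the fibres.

On an irreducible component of a general fibre, $g$ is not constant, the $w_i$ restrict to rational functions $z_i$, which are non-zero for $i\geq1$, and the displayed identity still holds. The function field of this component is a finite extension of $\C(g,b)$, so it embeds in $Y$ over $\C(g,b)$.\hfill$\Box$

\medskip
As $dz=\delta z\,dg$ for every $z\in Y$, the claim turns \eqref{forms} into
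\begin{equation}\label{forms2}
\tau=d(z_0+a_0)+\sum_{i=1}^me_i\frac{d(z_ia_i)}{z_ia_i}.
\end{equation}

Consider case (i). By \eqref{forms2} and Fact\,\ref{AxR} we have $z_ia_i\in k$, and hence $z_i'/z_i\in k$, for all $i\geq1$. By the claim,
\[
(t-z_0)'=\sum_{i=1}^me_i\frac{z_i'}{z_i}.
\]
The left-hand side is not zero, because $t\notin Y$. Thus some $z_i$ with $i\geq1$ is not constant, and $g$ is multiplicative. The right-hand side belongs to $Yg'\cap k=\C u'$, so $t\in Y+\C u$.

In case (ii), we merge $\tau=dt/t$ with the term $i=1$ of \eqref{forms2}. Fact\,\ref{AxR} then gives $z_0+a_0\in k$, and $z_ia_i\in k$ for $i\geq2$. Hence $z_0'\in k$, and $z_i'/z_i\in k$ for $i\geq2$. By the claim, $v:=t/z_1$ satisfies
\[
\frac{v'}{v}=z_0'+\sum_{i=2}^me_i\frac{z_i'}{z_i}.
\]
Since $t\notin Y$, one of $z_0,z_2,\ldots,z_m$ is not constant, so $g$ is exceptional. Moreover, $v'/v\in Yg'\cap k=\C u'$. Therefore $v\in\EP(u)$, and $t=z_1v$ has the required form.
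\end{proof}

\begin{theorem}\label{field theorem}
Let $k$ be a base field and let $g\in F(k)\setminus k$.

\emph{(1)} If $g$ is not exceptional over $k$, then $D_g\cap F(k)=Y$.

\emph{(2)} If $g$ is exceptional over $k$ with parameter $u$, then $D_g\cap F(k)$ is the $Y$-span of $\EP(u)$.

\noindent In both cases, every element of $D_g\cap F(k)$ lies in an elementary extension of $(\C(g),\delta)$.
\end{theorem}
\begin{proof}
Let $h\in D_g\cap F(k)$. We can choose the ring $R$ of Fact\,\ref{PV} so that $g,h\in\Eb$, and then apply Proposition\,\ref{commutative}. If $g$ is not exceptional, then $p=q=0$ by Proposition\,\ref{order one}, so $h\in Y$. If $g$ is exceptional, the same proposition shows that the $s_i$ and the $t_j^{\pm1}$ belong to the $Y$-span of $\EP(u)$. This span is a ring, so it contains $h$. The opposite inclusions follow from $Y\subseteq F(k)$ and Lemma\,\ref{parameter}(2).

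For the last assertion, note that $u$ is either an element of $Y$ or a constant multiple of a logarithm of one, and that $\EP(u)$ is generated by $u$ and by exponentials of its constant multiples.
\end{proof}

\section{The classification}\label{Sclass}

We now pass from the field $F(k)$ to the ring $D(k)$. The next lemma deals with algebraic outer functions. It follows Singer's approach \cite{Singer} to the theorem of Harris and Sibuya, and we include it only for completeness.

\begin{lemma}\label{curve}
Let $g\in D(k)\setminus k$ be non-multiplicative over $k$, and let $h\in D(k)\cap Y$. Then $g,h\in\C[w]$ for some $w\in D(k)\cap\C(g,h)$.
\end{lemma}
\begin{proof}
Take $R$ as in Fact\,\ref{PV} with $g,h\in R$. The integral closure $A$ of $\C[g,h]$ in $\C(g,h)$ is contained in $R$, and it is the coordinate ring of a smooth affine curve $X$. Choose a subgroup $T$ of $G$, isomorphic to $\Ga$ or $\Gm$, which does not fix $g$. Its coaction restricts to a homomorphism $A\to\Eb\otimes_\C\C[T]$ whose image is not contained in $\Eb$. Thus $T$ dominates $X$ over $\Eb$, so $X$ has genus zero and at most two points at infinity. In other words, $A=\C[w]$ or $A=\C[w,w^{-1}]$ for some $w$.

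In the second case $w$ is a unit of $R$. By Fact\,\ref{groups}(3), $G$ then multiplies $w$ by constants, so $w'/w\in E^G=k$. This is impossible, since $w\in Y\setminus\C$ and $g$ is not multiplicative.
\end{proof}

\begin{theorem}\label{ring theorem}
Let $k$ be a base field and let $g\in D(k)\setminus k$. Exactly one of the following holds.

\emph{(1)} $g$ is not exceptional, and $D_g\cap D(k)$ is the union of the rings $\C[w]$, where $w\in D(k)\cap Y$ and $g\in\C[w]$.

\emph{(2)} $g$ is additive, $g\in\C[u]$ for a parameter $u$, and $D_g\cap D(k)=\EP(u)$.

\emph{(3)} $g$ is multiplicative, $g\in\C[z,z^{-1}]$ for some $z\in Y$ such that $z'/z=u'$ for a parameter $u$, and $D_g\cap D(k)=\EP(u)$.
\end{theorem}
\begin{proof}
The three cases exclude each other by Lemma\,\ref{parameter}(1). If $g$ is not exceptional, then (1) follows from Theorem\,\ref{field theorem}(1) and Lemma\,\ref{curve}.

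Suppose that $g$ is exceptional with parameter $u$, and let $h\in D_g\cap D(k)$. Take $R$ with $g,h\in R$, and take $\xi$ as in Lemma\,\ref{translation}. By Fact\,\ref{PV}(1), a non-zero polynomial in $\xi$ with constant coefficients annihilates $h$. By Lemma\,\ref{V}, the same is true of $\eta_\xi$. These two derivations commute, so $\C[\xi,\eta_\xi]h$ is finite-dimensional. It is stable under $\xi-\eta_\xi=\partial_u$, and hence $h\in\EP(u)$. Together with Lemma\,\ref{parameter}(2), this gives $D_g\cap D(k)=\EP(u)$.

In particular $g\in\EP(u)\cap Y$, and we conclude by Lemma\,\ref{parameter}(3). In the multiplicative case we replace $z$ by a root of it and rescale $u$.
\end{proof}

We can now prove the main result. It applies in particular to germs of holomorphic functions, through their Taylor series.

\begin{theorem}\label{main}
Let $f\in\C[[y]]$ and $g\in x\C[[x]]$ be D-finite. Then $f(g)$ is D-finite if and only if the pair $(f,g)$ is of at least one of the following types.

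\smallskip
\noindent\emph{(1)} $g$ is algebraic.

\noindent\emph{(2)} $g=P(w)$ and $f(P(t))$ is a polynomial, where $P\in t\C[t]$ and $w\in\Pu$ is D-finite of positive order.

\noindent\emph{(3)} $g=P(u)$ and $f(P(t))$ is an exponential polynomial, where $P\in t\C[t]$, and $u\in\Pu$ has positive order and algebraic derivative.

\noindent\emph{(4)} $g=P(e^u)$ and $f(P(e^t))$ is an exponential polynomial, where $P$ is a Laurent polynomial with $P(1)=0$, and $u$ is as in \emph{(3)}.
\end{theorem}
\begin{proof}
Let $h:=f(g)$. For type (1), $h$ is D-finite by \cite{Stanley}. For type (2) it is a polynomial in $w$. For types (3) and (4) it is a polynomial in $u$ and finitely many $e^{\lambda u}$, all of which are D-finite.

Conversely, suppose that $h$ is D-finite and that $g$ is transcendental. Then $h\in D_g\cap D(k_0)$, and we apply Theorem\,\ref{ring theorem}. Note that $Y\subseteq\Pu$, and that substituting a non-zero series of positive order is an injective operation on $\C[[t]]$.

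If $g$ is not exceptional, then $g=P(w)$ and $h=Q(w)$ for some polynomials $P,Q$ and some D-finite $w\in\Pu$. The order of $w$ is non-negative, because $P$ is not constant. Subtracting its constant term from $w$, we get $P(0)=0$ and $f(P(t))=Q(t)$, which is type (2). If $g$ is additive, then $g=P(u)$ with $u\in\Pu$, and $h\in\EP(u)$. The same normalisation gives type (3).

Finally, let $g$ be multiplicative. Then $g=P(z)$ for a Laurent polynomial $P$ and some $z\in\Pu$ with $z'/z=u'\in k_0$, and $h\in\EP(u)$. If $z$ has order zero, we scale it so that its constant term is $1$ and take $u=\log z$. This is type (4). Otherwise we may assume that $z$ has positive order, replacing it by $z^{-1}$ if necessary. Then $g$ and $h$ are Puiseux series in $z$ of non-negative order, annihilated by non-zero polynomials in $\partial_u=z\,d/dz$. Hence they are polynomials in some root $w=z^{1/n}$. Since $w'/w\in k_0$, the series $w$ is D-finite, and the pair is of type (2).
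\end{proof}

\begin{remark}
Types (3) and (4) both contain pairs of transcendental series. Let $\lambda\in\C\setminus\Q$. The pair $f=\cos(\lambda\sqrt y)$, $g=(\arcsin x)^2$ is of type (3). The pair $f={}_2F_1(\lambda,-\lambda;\frac12;-\frac y2)$, $g=\cosh x-1$ is of type (4), with $f(g)=\cosh(\lambda x)$.
\end{remark}

\section{Consequences for generating series}

Following \cite{JPS}, the D$^0$-finite series are the polynomials, and a series is \emph{D$^{n+1}$-finite} if it satisfies a non-trivial linear differential equation with D$^n$-finite coefficients. A composition of $n$ D-finite series is D$^n$-finite. If we put $k_{n+1}:=F(k_n)$, then every D$^n$-finite series belongs to $k_n$.

\begin{corollary}\label{levels}
Let $f_1,\ldots,f_n\in x\C[[x]]$ be D-finite. Suppose that $f_1$ is transcendental and that none of $f_2,\ldots,f_n$ is elementary. Then $f_n\circ\cdots\circ f_1$ is transcendental over the field generated by all \emph{D}$^{n-1}$-finite series.
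\end{corollary}
\begin{proof}
We show by induction that $g_j:=f_j\circ\cdots\circ f_1$ belongs to $k_j\setminus k_{j-1}$. This is clear for $j=1$. If it holds for $j$, then $g_{j+1}\in D_{g_j}\subseteq D(k_j)\subseteq k_{j+1}$. If $g_{j+1}$ were in $k_j=F(k_{j-1})$, then $f_{j+1}$ would be elementary by Theorem\,\ref{field theorem}.
\end{proof}

To deal with integer coefficients we need the following case of Grothendieck's conjecture on $p$-curvatures. It is due to D.V.\,and G.V.\,Chudnovsky \cite{Chudnovsky} and Y.\,Andr\'e \cite[Ch.\,VIII]{Andre}; see also \cite[Thm.\,2.9]{Bost}.

\begin{fact}\label{CA}
Let $z$ be a non-zero Laurent series with coefficients in a finitely generated subring of $\overline\Q$. If $z'$ or $z'/z$ is algebraic, then $z$ is algebraic.
\end{fact}

\begin{corollary}\label{integer}
Let $g\in x\Z[[x]]$ be transcendental, and let $f\in\C[[y]]$ be D-finite.

\emph{(1)} If $g\in k_1$ and $f$ is transcendental, then $f(g)\notin k_1$.

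\emph{(2)} If $g$ is D-finite, then $f(g)$ is D-finite if and only if $(f,g)$ is of type \emph{(2)} in Theorem\,\emph{\ref{main}}.
\end{corollary}
\begin{proof}
By Theorem\,\ref{field theorem} and the proof of Theorem\,\ref{main}, it is enough to show that $g$ is not exceptional over $k_0$. Suppose that $z\in Y\setminus\C$ satisfies $\Psi(x,z')=0$ or $\Psi(x,z'/z)=0$ for a non-zero polynomial $\Psi$. We can write $z=A(g^{1/e})$, where $e\geq1$ and $A\in\C((t))$ is a root of a non-zero polynomial $\Phi(t,\cdot)$.

By Eisenstein's theorem, the coefficients of $A$, $\Phi$ and $\Psi$ lie in a finitely generated $\overline\Q$-algebra. In this algebra we invert a non-zero coefficient of each of $\Phi$ and $\Psi$, and the leading coefficients of $A$ and $dA/dt$. Then we apply a $\overline\Q$-algebra homomorphism to $\overline\Q$. This leaves $g^{1/e}$ unchanged and preserves all the properties of $z$ listed above. We may therefore assume that $A\in\overline\Q((t))$.

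By Eisenstein's theorem again, and because $g\in\Z[[x]]$, the coefficients of $A$ and of $g^{\pm1/e}$ lie in a finitely generated subring of $\overline\Q$. So do those of $z$, which is a Laurent series in $x^{1/e}$. Fact\,\ref{CA} gives $z\in k_0\cap Y=\C$, a contradiction.
\end{proof}

Next, let $r\geq1$ be an integer. Each $M\in1+x\C[[x]]$ determines a unique power series $B$ such that
\begin{equation}\label{MB}
M(x)=B\big(xM(x)^r\big).
\end{equation}
For $r=1$ this is the relation between moments and free cumulants \cite{NS}. It is known that $B$ is algebraic, and hence D-finite, when $M$ is algebraic; see N.R.\,Rao and A.\,Edelman \cite{RE}. In the opposite direction, M.\,Klazar \cite{Klazar} showed that the numbers of connected chord diagrams, which are the free cumulants of the Gaussian law, are not P-recursive. This is an instance of a general phenomenon.

\begin{corollary}\label{scheme}
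The series $M$ and $B$ in \eqref{MB} are both D-finite if and only if they are both algebraic.
\end{corollary}
\begin{proof}
Let $g:=xM^r$. If $M$ is algebraic, then $\C(g,B(g))$ has transcendence degree one, so $B$ is algebraic. It remains to exclude that $M$ and $B$ are D-finite and $M$ is transcendental. In that case $g$ is D-finite and transcendental, and $(B,g)$ is of type (2), (3) or (4) in Theorem\,\ref{main}. For type (2) we get $x=g/M^r\in\C(w)$. Then $w$ and $g$ are algebraic, a contradiction.

For types (3) and (4), $g$ is exceptional with parameter $u$. Moreover, $g=H_0(u)$ and $M=H_1(u)$ for non-zero exponential polynomials with $H_0(0)=0$ and $H_1(0)=1$. Take a Picard--Vessiot ring over $k_0$ which contains $M$, and take $\xi$ as in Lemma\,\ref{translation}. Then $\xi g=\partial_ug=H_0'(u)$. Since $\xi$ commutes with $\partial_u$, we also have $\xi M=H_2(u)$ for some exponential polynomial $H_2$. Now $\xi x=0$ gives $\xi g/g=r\,\xi M/M$, that is,
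\[
H_0'H_1=rH_0H_2 .
\]
If $H_0$ has order $\nu\geq1$ at $0$, then the left-hand side has order $\nu-1$, whereas the right-hand side has order at least $\nu$. This is a contradiction.
\end{proof}

For example, take $r=2$ and let the coefficients of $M$ be the squares of the Catalan numbers. Then $M$ is D-finite and transcendental, and $B$ counts the irreducible meandric systems of S.K.\,Lando and A.K.\,Zvonkin \cite{LZ}. Hence their generating series is not D-finite.

We close with free products. Let $\Gamma$ be a non-trivial group and $S\subseteq\Gamma\setminus\{1\}$ a finite symmetric generating set. The $n$th coefficient of the \emph{cogrowth series} of $(\Gamma,S)$ is the number of words of length $n$ over $S$ which represent the identity. Algebraicity of this series passes to free products (see \emph{e.g.} \cite{BLM}), but D-finiteness does not.

\begin{corollary}\label{cogrowth}
Let $M_1$, $M_2$ and $M$ be the cogrowth series of $(\Gamma_1,S_1)$, $(\Gamma_2,S_2)$ and $(\Gamma_1*\Gamma_2,S_1\sqcup S_2)$. Suppose that $M_1$ is D-finite and transcendental, and that $M_2$ is either algebraic or equal to $M_1$. Then $M$ is transcendental over the field generated by all D-finite series.
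\end{corollary}
\begin{proof}
Let $B_1$, $B_2$ and $B$ be given by \eqref{MB} with $r=1$. By the additivity of free cumulants, due to D.\,Voiculescu (see \cite{NS}), we have $B=B_1+B_2-1$. Put $w:=xM(x)$ and $f(y):=yM_1(y)$. Since $f\in y+y^2\Z[[y]]$, there is a unique $g\in x\Z[[x]]$ with $f(g)=w$. Then $B(w)=w/x$ and $B_1(w)=w/g$. According to the hypothesis on $M_2$, we write the relation $B=B_1+B_2-1$ as
\[
\frac1x-\frac1g=\frac{B_2(w)-1}{w}\qquad\text{or}\qquad\frac2g-\frac1x=\frac1w .
\]
In the first case, $(B_2(t)-1)/t=|S_2|\,t+\cdots$ is algebraic and not constant. Hence, in both cases, $\C(x,g)^{alg}=\C(x,w)^{alg}$.

If $g$ were algebraic, then $w=f(g)$ would be algebraic over $\C(g)$, contrary to the transcendence of $M_1$. So $g$ is transcendental. If $M$ belonged to $k_1$, then so would both $g$ and $f(g)$, which contradicts Corollary\,\ref{integer}(1).
\end{proof}

\end{document}
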